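\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ov}{\overline}

\title{Tameness of partially hyperbolic dynamics in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a $C^1$ generic diffeomorphism of a closed $3$-manifold, every chain recurrent class with a partially hyperbolic splitting into three line bundles is isolated. This proves the tameness conjecture for partially hyperbolic diffeomorphisms in dimension three. Far from homoclinic tangencies, it leaves infinitely many sinks or sources as the only possible obstruction to tameness.
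\end{abstract}

\maketitle

\section{Introduction}

The recurrent dynamics of a diffeomorphism splits into chain recurrent classes, and the diffeomorphism is called \emph{tame} when their number is finite. Hyperbolic systems are tame. The known generic examples with infinitely many classes all come from homoclinic tangencies. J.~Yang \cite[Conjecture 3]{Y} and C.~Bonatti \cite{Bo} conjectured that there are no others.

\medskip
\noindent{\bf Tameness conjecture:} {\it A $C^1$ generic diffeomorphism which cannot be approximated by diffeomorphisms with a homoclinic tangency is tame.}
\medskip

As a first open case, Yang singles out a small neighborhood of $A\times Id$ on $\mathbb T^2\times S^1$, where $A$ is a linear Anosov map. We settle this case, and every partially hyperbolic case in dimension three. Throughout, $M$ is a closed $3$-manifold, and partial hyperbolicity means a splitting $E^s\oplus E^c\oplus E^u$ into three line bundles.

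\medskip
\noindent{\bf Theorem 1:} {\it There is a generic subset $R\subset{\rm Diff}^1(M)$ such that, for $f\in R$, every partially hyperbolic chain recurrent class of $f$ is an isolated homoclinic class.}

\medskip
\noindent{\bf Theorem 2:} {\it The tame diffeomorphisms contain a $C^1$ open and dense subset of the partially hyperbolic diffeomorphisms of $M$.}

\medskip
\noindent{\bf Theorem 3:} {\it A $C^1$ generic diffeomorphism of $M$ far from homoclinic tangencies is tame, unless it has infinitely many sinks or sources.}
\medskip

Theorem 2 applies near $A\times Id$ and near the time one map of any Anosov flow on $M$. It needs no assumption on orientability, dynamical coherence or the size of the center exponents. Theorem 3 reduces the conjecture in dimension three to the finiteness of sinks far from tangencies, for which a proof is announced in \cite{CPS}. We do not prove that finiteness here, and we do not treat higher dimensions.

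On surfaces the conjecture follows from the work of Pujals and Sambarino \cite{PS}. In higher dimension, Yang \cite{Y} showed that far from tangencies the Lyapunov stable classes are generically homoclinic classes. Crovisier, Sambarino and D.~Yang \cite{CSY} described the splitting of every class. Crovisier and Pujals \cite{CP} obtained finiteness of attractors far from tangencies and heterodimensional cycles. The closest result is due to Crovisier, Potrie and Sambarino \cite{CPS}, who proved the analogues of Theorems 2 and 3 for the number of \emph{quasi-attractors}. Their argument uses that a quasi-attractor is saturated by strong unstable leaves. A class of saddle type need not contain any leaf, and these classes are the main difficulty here.

We study a set on which infinitely many classes accumulate. If a smallest non-hyperbolic part of it contains a continuum, a geometric argument leads to a contradiction with \cite{CP} or \cite{CPS}. If that part is totally disconnected, we perturb the dynamics nearby to a skew product given by finitely many interval maps, and we prove a tameness theorem for such families of maps. That proof uses the shortcuts of Hayashi \cite{H} and Bonatti--Crovisier \cite{BC}, a form of Ma\~n\'e's ergodic closing lemma \cite{M2}, and the blenders of Bonatti--D\'iaz \cite{BD1,BD2}. Affine approximation of Cantor dynamics in the $C^1$ topology appears in \cite{Mo,ACW}, and finiteness of attractors for step skew products in \cite{KV}.

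In \S3 we collect known results. In \S4 we introduce systems of interval maps and state a technical lemma. In \S5 we state the main lemma and deduce the theorems. The main lemma is proved in \S6 and the technical lemma in \S7.

\section{Definitions and Notations}

We write $x\dashv y$ if for every $\varepsilon>0$ there is an $\varepsilon$-pseudo orbit from $x$ to $y$. We use the same symbol for chain recurrent classes. A class is \emph{isolated} if it is open in the chain recurrent set. The \emph{index} of a hyperbolic periodic point is its stable dimension.

A compact invariant set $K$ is \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into line bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. The \emph{center exponent} of an invariant measure is the integral of $\log\|Df|_{E^c}\|$. If $K$ is chain transitive, it is hyperbolic exactly when its center exponents are all negative or all positive.

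The splitting and the strong manifolds $W^{ss},W^{uu}$ extend continuously to the orbits of nearby diffeomorphisms which stay near $K$. We also use locally invariant center-stable and center-unstable plaques \cite{HPS}. A point whose forward (backward) orbit stays close enough to that of $y\in K$ lies in the center-stable (center-unstable) plaque of $y$.

\begin{dfn}\label{abs}
A partially hyperbolic set $K$ is \emph{absorbing} if there is a hyperbolic periodic point $p$ of index $2$ such that:
\begin{itemize}
\item[a)] for some $x\in K$, the leaf $W^{uu}(x)$ meets $W^s(p)$ transversally;
\item[b)] for some $y\in K$ there is a compact arc $\sigma\subset W^{ss}(y)$ such that every arc $C^1$ close to $\sigma$ contains a point $z$ with $p\dashv z$.
\end{itemize}
\end{dfn}

\begin{rk}\label{absrk}
Suppose $K$ is absorbing and lies in a partially hyperbolic class $C$. Let $C'$ be a class contained in a small neighborhood of $C$ and passing close enough to $x$ and $y$. Then $C'\dashv p$ by a) and $p\dashv C'$ by b). So $C'$, like $C$ itself, is the class of $p$.
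\end{rk}

\section{Generic properties}

\begin{pro}\label{gen}
There is a generic subset $R_0\subset{\rm Diff}^1(M)$, invariant under $f\mapsto f^{-1}$, such that for $f\in R_0$:
\begin{itemize}
\item[1)] Periodic points are hyperbolic and dense in the chain recurrent set. The class of a periodic point $p$ is its homoclinic class $H(p)$, and it is a quasi-attractor if it contains $W^u(p)$. If $f$ is tame, so is every diffeomorphism near $f$.
\item[2)] A partially hyperbolic homoclinic class which is a quasi-attractor is either hyperbolic or contains periodic points of different indices.
\item[3)] Let $\Lambda$ be a partially hyperbolic set saturated by strong stable leaves, and let $\gamma>0$ be small. If $x\ne y$ are points of $\Lambda$, close enough on one strong unstable leaf, there are points $x'\in W^{ss}_{loc}(x)$ arbitrarily near $x$ with $W^{uu}_\gamma(x')\cap W^{ss}_\gamma(y)=\emptyset$.
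\item[4)] If $f$ is far from tangencies and has finitely many sinks and sources, every class is hyperbolic or partially hyperbolic.
\end{itemize}
\end{pro}

\begin{proof}
For 1) see \cite{BC}, \cite[\S2.3]{C2} and \cite[\S2]{CP}. Item 2) is proved in \cite{CP} (see \S1.3, item 7, and the end of \S2 there). Item 3) is \cite[Theorem 2.1]{CPS} for $f^{-1}$. Item 4) follows from \cite{CSY}, as explained in the proof of Theorem B of \cite{CPS}.
\end{proof}

The next two results need no genericity. The first is contained in \cite[Proposition 1.4]{C1} and its proof. The second is Kato's extension \cite{K} of a theorem of Ma\~n\'e \cite{M1}.

\begin{pro}\label{hypmeas}
Let $\mu$ be an ergodic measure on a partially hyperbolic set, with negative center exponent. The class of its support contains a periodic point $p$ of index $2$ such that $W^{uu}(x)$ meets $W^s(p)$ transversally for some $x\in{\rm supp}\,\mu$.
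\end{pro}

\begin{pro}\label{kato}
Let $f$ be a homeomorphism of a compact metric space $X$ which is not totally disconnected. Suppose that, for some $r>0$, every non-trivial continuum has an iterate of diameter larger than $r$. Then $f$ is not minimal. Moreover there are arbitrarily small $r'>0$ and non-trivial continua all of whose forward iterates, or all of whose backward iterates, have diameter at most $r'$.
\end{pro}

\section{Systems of interval maps}

Fix a finite set of letters $e$ and compact intervals $D'_e,\hat D_e\subset\R$ with $D'_e\subset\Int\hat D_e$. A \emph{system} $g$ consists of $C^1$ diffeomorphisms $g_e$ of $\R$ and compact intervals $D_e$ with $D'_e\subset\Int D_e$ and $D_e\subset\Int\hat D_e$. Two systems are close if the maps are $C^1$ close on the $\hat D_e$ and the endpoints of the $D_e$ are close. This gives a Baire space.

An \emph{arrow} is a pair $(e,x)$ with $x\in D_e$. It goes from $x$ to $g_e(x)$, and it is \emph{interior} if $x\in\Int D_e$. A \emph{path} is a sequence of consecutive arrows. We identify its \emph{word} of letters with the corresponding composition of maps.

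For $A\subset\R$, let $F^+(A)$ be the set of points reached from $A$ by an interior path, possibly of length zero. Let $F^-(A)$ be the set of points from which $A$ is reached in this way. Both are open when $A$ is open.

A \emph{cycle} is a simple closed interior path. It is \emph{contracting} or \emph{expanding} according to the derivative of its word. For an expanding cycle $\Gamma$, the open set $W^u(\Gamma)$ consists of the points having an interior backward path which follows the letters of $\Gamma$ and converges to $\Gamma$. For a contracting cycle, $W^s(\Gamma)$ is defined likewise.

Allowing small jumps before and after each arrow defines pseudo paths, the relation $x\dashv y$, and chain recurrent classes in $\R$. The relation $\dashv$ is closed in $(g,x,y)$. A \emph{trapping region} is a finite union $U$ of bounded open intervals with disjoint closures such that $g_e(\ov U\cap D_e)\subset U$ for all $e$. Conley's theory holds in this setting \cite{Ak}. A compact set which is forward invariant under $\dashv$ has arbitrarily small trapping neighborhoods. Every class has arbitrarily small neighborhoods $U\setminus\ov{U'}$, with $U,U'$ trapping.

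The shift acts on the compact space of bi-infinite paths. The \emph{exponent} of an invariant measure is the integral of $\log|g_e'(x)|$. A compact invariant set of paths is \emph{hyperbolic} if its exponents are all negative or all positive.

\begin{dfn}
A \emph{blender} is an interval $J=(p_1,p_2)$ together with two words $W_1,W_2$ which give interior paths from every point of $\ov J$ and satisfy $W_i(p_i)=p_i$ and $1/2<W_i'<1$ on $\ov J$. A set of paths is \emph{captured} if, for some blender $J$, it has a point in $F^+(J)$ and a point in $F^-(J)$.
\end{dfn}

Blenders persist under perturbation. Since $W_1(\ov J)\cup W_2(\ov J)=\ov J$, a blender lies in a single class.

\begin{lem}[Technical lemma]\label{tech}
For a dense set of systems the following holds. Every compact chain transitive set of bi-infinite paths, all of whose arrows $(e,x)$ satisfy $x\in D'_e$, is hyperbolic or captured.
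\end{lem}

\section{Proof of Theorems 1, 2 and 3}

\begin{lem}[Main lemma]\label{main}
For a generic $f\in{\rm Diff}^1(M)$, every totally disconnected, chain transitive, partially hyperbolic set is hyperbolic or absorbing.
\end{lem}

Let $R$ be the set of $f\in R_0$ such that $f$ and $f^{-1}$ satisfy this lemma.

\subsection*{Proof of Theorem 1}
Let $C$ be a partially hyperbolic class of $f\in R$. By Proposition \ref{gen}\,1) it is enough to show that $C$ is isolated. Otherwise there are classes $C_n\ne C$ which converge in the Hausdorff topology to a chain transitive set $K\subset C$. The relations $C\dashv C_n$ and $C_n\dashv C$ cannot both hold.

\begin{lem}\label{cross}
Let $y\in K$, and let $D$ be a disc in the center-stable cone containing $W^{ss}_{loc}(y)$. Let $Q\subset C$ be a compact set near $y$ whose projections along local strong unstable leaves, to $D$ and to nearby discs, are connected. If the projection to $D$ has points on both sides of $W^{ss}_{loc}(y)$, then $C\dashv C_n$ for large $n$. Exchanging stable and unstable gives $C_n\dashv C$.
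\end{lem}

\begin{proof}
Take $y_n\in C_n$ converging to $y$, and discs $D_n\supset W^{ss}_{loc}(y_n)$ converging to $D$. For large $n$ the projection of $Q$ to $D_n$ has points on both sides of $W^{ss}_{loc}(y_n)$, so it meets this arc. Thus a strong unstable leaf of $C$ meets a strong stable leaf of $C_n$.
\end{proof}

\begin{lem}\label{cont}
A continuum $Q\subset K$ whose backward iterates are all small lies in a strong unstable leaf. If its forward iterates are all small, it lies in a strong stable leaf.
\end{lem}

\begin{proof}
In the first case $Q$ and its local strong unstable leaves lie in a center-unstable plaque $P$, where these leaves are ordered. If $Q$ meets two leaves, some $y\in Q$ has points of $Q$ on both sides of $W^{uu}_{loc}(y)$ in $P$. Lemma \ref{cross}, applied in the disc $P$, gives $C_n\dashv C$.

The projection of $Q$ to a center-stable disc $D\supset W^{ss}_{loc}(y)$ is an arc of $P\cap D$ with $y$ in its interior. This arc is transverse to $W^{ss}_{loc}(y)$ in $D$, so $C\dashv C_n$ as well, a contradiction. The second case is symmetric.
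\end{proof}

The set $K$ is not hyperbolic, since otherwise local product structure would give $C_n=C$. By Proposition \ref{hypmeas}, a negative center exponent on $K$ implies $C_n\dashv C$, and a positive one implies $C\dashv C_n$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that all center exponents on $K$ are non-positive and that one of them is zero.

Let $K_0\subset K$ be minimal among the compact invariant sets which carry a measure with zero center exponent. It is the support of an ergodic measure, hence transitive. Its proper compact invariant subsets are hyperbolic of index $2$.

By the main lemma and Remark \ref{absrk}, $K_0$ is not totally disconnected. By Lemma \ref{cont}, a continuum in $K_0$ with all iterates small is a point, so Proposition \ref{kato} applies. It has two consequences. First, $K_0$ has a proper compact invariant subset. Hence $C_n\dashv C$ for large $n$, and
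\begin{equation}\label{no}
C\dashv C_n\quad\text{fails for all large }n.
\end{equation}
Second, by Lemma \ref{cont}, $K_0$ contains a strong unstable arc or a strong stable arc. Limits of the iterates of this arc give a non-empty compact invariant set $\Lambda\subset K_0$ saturated by the corresponding leaves.

\medskip
\noindent{\bf Case A:} $\Lambda$ is saturated by strong unstable leaves.

A minimal subset of $\Lambda$ is a proper subset of $K_0$, so it is hyperbolic of index $2$. By Proposition \ref{hypmeas}, a leaf of $\Lambda$ crosses $W^s(p)$ for some periodic point $p\in C$ of index $2$. The inclination lemma gives $W^u({\rm Orb}(p))\subset\Lambda$. So $C=H(p)\subset\Lambda\subset K_0$, and $C$ is a quasi-attractor. It is not hyperbolic, and all its periodic points have index $2$. This contradicts Proposition \ref{gen}\,2).

\medskip
\noindent{\bf Case B:} $\Lambda$ is saturated by strong stable leaves.

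We first find three points of $\Lambda$ on one local strong unstable leaf. Choose $m$ so that $f^{-m}$ expands $E^s$ by more than $4m+4$. Then choose a small $a>0$, and a much smaller ball $B$ centered on $K_0$.

Let $\sigma\subset\Lambda$ be a strong stable arc of length $a$. The points of $\sigma$ which visit $B$ during $m$ backward iterations have their images in at most $m$ very short subarcs of $f^{-m}(\sigma)$. The rest of $f^{-m}(\sigma)$ contains an arc of length $3a$, hence two separated arcs of length $a$. Repeating this, we see that the maximal invariant set $\Gamma$ of $\Lambda\setminus B$ has positive entropy.

Since $\Gamma\ne K_0$, it is hyperbolic of index $2$. Take a measure $\mu$ on $\Gamma$ and a partition $\mathcal P$ of small diameter with $h(\mu,\mathcal P)>0$. The atoms of $\mathcal P^-=\bigvee_{k\ge1}f^k\mathcal P$ lie in local strong unstable leaves. If each had at most two points, then for all $n$
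\[
n\,h(\mu,\mathcal P)=H_\mu\Big(\bigvee_{0\le k<n}f^{-k}\mathcal P\ \Big|\ \mathcal P^-\Big)\le\log2,
\]
which is impossible. Iterating backward, we obtain three distinct points $x_1,x_2,x_3\in\Lambda$ on one strong unstable leaf, as close together as we wish.

Let $\sigma_i\subset\Lambda$ be short strong stable arcs centered at the $x_i$, much longer than the distances between these points. Project them along strong unstable leaves to a center-stable disc $D$ through $x_1$. We obtain simple arcs $\alpha_i$ through $x_1$, which cross a small square around $x_1$ from left to right.

Let $\{i,j,k\}=\{1,2,3\}$. By \eqref{no} and Lemma \ref{cross}, with $y=x_i$ and $Q=\sigma_j\cup\sigma_k$, the projections of $\sigma_j$ and $\sigma_k$ to a disc containing $\sigma_i$ lie on the same closed side of $\sigma_i$. Moving this disc continuously to $D$ does not change the sides, because local strong unstable leaves are disjoint or coincide. So each $\alpha_i$ has the other two arcs weakly above it, or both weakly below it.

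For two indices $i\ne j$ the alternative is the same, say above. Every point of $\alpha_i$ near $x_1$ is a limit of points which can be joined to the bottom of the square by paths lying strictly below $\alpha_i$. These paths avoid $\alpha_j$, so those points are below $\alpha_j$. Thus, near $x_1$, the arc $\alpha_i$ is both weakly below and weakly above $\alpha_j$, and is therefore contained in $\alpha_j$. This contradicts Proposition \ref{gen}\,3). \qed

\subsection*{Proof of Theorems 2 and 3}
Hyperbolic classes are isolated. Let $f\in R$ be partially hyperbolic, or be far from tangencies with finitely many sinks and sources. By Theorem 1 and Proposition \ref{gen}\,4), all its classes are isolated, so by compactness there are finitely many. The openness in Theorem 2 comes from Proposition \ref{gen}\,1). \qed

\section{Proof of the main lemma}

Let $V'$ range over the finite unions of elements of a countable basis of $M$. Let $\mathcal O(V')$ be the interior of the set of diffeomorphisms for which every chain transitive partially hyperbolic set in $\ov{V'}$ is hyperbolic or absorbing. A generic diffeomorphism lies in the boundary of no $\mathcal O(V')$. So it suffices to prove the following: \emph{if $K$ is a totally disconnected partially hyperbolic set of any $f$, then $f\in\ov{\mathcal O(V')}$ for some $V'\supset K$.}

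\subsection{Words and tubes}
Use an adapted metric \cite{G}. Given $\kappa>0$, cover $K$ by small open sets $V_i$ with disjoint closures, carrying charts $x=(s,c,u)$ almost aligned with the splitting. Call $(i,j)$ \emph{allowed} if $f(\ov{V_i})\cap\ov{V_j}\neq\emptyset$.

If the $V_i$ are small enough, the following holds for every smooth $g$ close to $f$ and every allowed pair. Near $\ov{V_i}$, the map $g$ coincides in the charts with a smooth diffeomorphism $g_{ij}$ of $\R^3$ such that
\[
\|Dg_{ij}-{\rm diag}(a^s_{ij},a^c_{ij},a^u_{ij})\|<\kappa ,
\]
and this difference vanishes outside a compact set. Here $|a^s|<\lambda\min(1,|a^c|)$ and $\max(1,|a^c|)<\lambda|a^u|$. The constant $\lambda<1$ and the bounds on $|a^*|^{\pm1}$ do not depend on $\kappa$. Choose neighborhoods $V'\Subset V''\Subset\bigcup V_i$ of $K$, and then fix $g$ as close to $f$ as desired.

For an allowed bi-infinite sequence $\omega$, the maps $g_{\omega_k\omega_{k+1}}$ have an invariant splitting $E^s_\omega\oplus E^c_\omega\oplus E^u_\omega$ on all of $\R^3$. The graph transform gives a center-stable and a center-unstable invariant graph. They meet along a curve $\gamma_\omega$ tangent to $E^c_\omega$, which we write as $x^\perp=\gamma_\omega(c)$, where $x^\perp=(s,u)$.

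Let $\delta>0$ be small. Let $n(\omega)$ and $m(\omega)$ be the least integers such that
\[
\prod_{0\le k<n}|a^u_{\omega_k\omega_{k+1}}|\ge\delta^{-1},\qquad
\prod_{-m\le k<0}|a^s_{\omega_k\omega_{k+1}}|\le\delta .
\]
The words $w(\omega)=\omega_{-m}\dots\omega_n$, with the position $0$ marked, are the vertices of a finite graph. Its edges $e$ are the pairs $(w(\omega),w(\sigma\omega))$, where $\sigma$ is the shift. We regard an edge as the union of the two overlapping words. Both ends of the window move monotonically under $\sigma$, so bi-infinite paths in this graph correspond exactly to allowed sequences.

For a vertex or an edge $w$, let $V_w$ be the set of points $x$ such that $g^k(x)\in V_{w_k}$ throughout the window. Distinct edges have disjoint sets $V_e$.

There are $\theta>0$, independent of $\kappa$, and $\beta>0$, tending to $0$ with $\kappa$, such that the following hold for small $\delta$ and $\rho=\delta^{1-\beta}$.
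\begin{itemize}
\item[(i)] If $w(\omega)=w(\omega')=w$, then $\gamma_{\omega'}$ and $V_w$ lie within distance $\rho$ of $\gamma_\omega$.
\item[(ii)] For such $\omega,\omega'$, the angle between $E^*_\omega(x)$ and $E^*_{\omega'}(x')$ is $O((\rho+|x-x'|)^\theta)$. For $\omega=\omega'$ it is $O(|x-x'|^\theta)$.
\item[(iii)] Forward compositions within the positive part of the window of an edge, and backward compositions within its negative part, have derivatives of norm at most $\delta^{-1-\beta}$.
\end{itemize}
Indeed, the distance to the center-stable graph is multiplied at each step by $|a^u|(1+O(\kappa))$, and symmetrically for the other graph. The windows have length comparable to $\log(1/\delta)$. This gives (i) and (iii), and (ii) is the usual H\"older continuity of dominated splittings. This is where we use that $E^s$ and $E^u$ are one-dimensional. We fix $\kappa$, before choosing $V'$ and $g$, so that
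\begin{equation}\label{beta}
(1-\beta)(1+\theta/2)>1+2\beta .
\end{equation}

\subsection{An invariant center coordinate}
For each vertex $w$ choose $\omega$ with $w(\omega)=w$, and put $\gamma_w=\gamma_\omega$. Along $\gamma_w$, consider the covector which vanishes on $E^s_\omega\oplus E^u_\omega$ and equals $1$ on $(\gamma_w'(c),1)$. Let $\nu(c)$ be its $dx^\perp$ component. The function $\nu$ is $\theta$-H\"older. Let $\tilde\nu$ be its mollification at scale $\sqrt\rho$, and put
\[
t_w(x)=c+\langle\tilde\nu(c),x^\perp-\gamma_w(c)\rangle .
\]
We have $|\tilde\nu-\nu|=O(\rho^{\theta/2})$ and $|\tilde\nu'|=O(\rho^{(\theta-1)/2})$. So, at distance $O(\rho)$ from $\gamma_w$, the differential $dt_w$ is within $O(\rho^{\theta/2})$ of that covector.

For an edge $e$ from $w$ to $w'$, let $(i,j)$ be its symbols at times $0$ and $1$. Choose a sequence $\omega$ extending $e$. Define a diffeomorphism $g_e$ of $\R$ by requiring $g_e\circ t_w=t_{w'}\circ g_{ij}$ on $\gamma_\omega$, and let
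\[
\Delta_e=g_e\circ t_w-t_{w'}\circ g_{ij}.
\]
Along $\gamma_\omega$, the differential $d\Delta_e$ vanishes on $E^c_\omega$. By (i) and (ii), it is $O(\rho^{\theta/2})$ on $E^s_\omega\oplus E^u_\omega$. Compare a point at distance $O(\rho)$ from $\gamma_w$ with the point of $\gamma_\omega$ having the same value of $t_w$. This shows that $d\Delta_e=O(\rho^{\theta/2})$ and $\Delta_e=O(\rho^{1+\theta/2})$ at all such points.

By the implicit function theorem there is a function $r_e$, satisfying the same two bounds, such that
\[
G_e=g_{ij}+r_e\,\partial_c\qquad\text{satisfies}\qquad t_{w'}\circ G_e=g_e\circ t_w .
\]
In the coordinates $y=x^\perp-\gamma_w(c)$ and $\tau=t_w(x)$ we therefore have
\[
G_e(y,\tau)=(H_e(y,\tau),g_e(\tau)).
\]
Here $\partial_yH_e$ is $O(\kappa)$-close to ${\rm diag}(a^s,a^u)$, $\partial_\tau H_e$ is small, and $H_e(0,\tau)=O(\rho)$.

Fix a large constant $b$ and let $Q_w=\{|y_s|,|y_u|\le b\rho\}$. Each $H_e(\cdot,\tau)$ maps the square $\{|y_s|,|y_u|\le b\rho\}$ across itself in the Markov way. So a bi-infinite path $(e_k)$ in the graph and a sequence with $\tau_{k+1}=g_{e_k}(\tau_k)$ determine a unique orbit of the maps $G_{e_k}$ in the boxes $Q_w$.

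Let $\chi_i$ be a smooth function supported in $V_i$, with values in $[0,1]$, equal to $1$ near $\ov{V''}\cap V_i$. Put $\chi_e=\prod_k\chi_{e_k}\circ g^k$, the product being over the window of $e$. This function is supported in $V_e$, and $|d\chi_e|\le\delta^{-1-2\beta}$ by (iii). Define
\[
G=g+\chi_er_e\,\partial_c\ \text{ on each }V_e,\qquad G=g\ \text{ elsewhere.}
\]
By \eqref{beta}, $G\to g$ in the $C^1$ topology as $\delta\to0$. We now fix a small $\delta$.

Points of $Q_w$ with the same $\tau$ are within $O(\rho)$ of each other. So we can choose finite unions of compact intervals $D'_e\subset\Int\hat D_e$ with two properties. Points of $Q_w\cap\ov{V'}\cap V_i$ have $\tau\in D'_e$, and points of $Q_w$ with $\tau\in\hat D_e$ lie in $V''\cap V_i$.

Take one letter for each component of $\hat D_e$, replace the part of $D'_e$ in it by its convex hull, and place the $\tau$-intervals of different vertices disjointly in $\R$. We obtain a system as in \S4. A small change of the $g_e$ produces a small change of the $r_e$ and of $G$. So we may assume that this system satisfies Lemma \ref{tech}.

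For $h$ close to $G$, put $F_e=G_e+\chi_e(h-G)$. This map is $C^1$ close to $G_e$, and it equals $h$ where $\chi_e=1$. We will use the following fact.
\begin{itemize}
\item[(R)] An orbit $(x_k)$ of the maps $F_{e_k}$ in the boxes, with $\tau_k\in\hat D_{e_k}$, is an orbit of $h$. Conversely, every $G$-orbit in $\ov{V'}$ is such an orbit for $h=G$, with $\tau_k\in D'_{e_k}$.
\end{itemize}
Indeed, in both cases $(x_k)$ is an $O(\rho^{1+\theta/2})$-pseudo orbit of $g$ contained in $V''$. By (iii) and \eqref{beta}, the $g$-orbit of $x_k$ stays very close to it throughout the window of $e_k$. Hence $\chi_{e_k}=1$ near $x_k$.

\subsection{Proof that $G\in\mathcal O(V')$}
Hausdorff limits of chain transitive sets are chain transitive, and hyperbolicity is open. By compactness, it is enough to consider one non-hyperbolic chain transitive set $K'\subset\ov{V'}$ of $G$, and to show that all invariant sets near $K'$, of all $h$ near $G$, are absorbing.

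By (R), $K'$ gives a chain transitive set of paths, whose exponents are the center exponents of $K'$. So this set is captured by a blender $J=(p_1,p_2)$ with words $W_1,W_2$. For small $\eta>0$, put $I=[p_1-\eta,p_2+\eta]$ and $J_0=(p_1+\eta,p_2-\eta)$. Then
\[
W_i(I)\subset\Int I,\qquad \ov{J_0}\subset W_1(J_0)\cup W_2(J_0),
\]
and there are $x,y\in K'$ with $\tau(x)\in F^-(J_0)$ and $\tau(y)\in F^+(J_0)$.

Consider the orbits of the $F_e$ which follow concatenations of $W_1$ and $W_2$, with $\tau\in I$ at the start of each word. By (R) they are orbits of $h$. They form a transitive hyperbolic set $\Lambda_h$ of index $2$. Let $p_h\in\Lambda_h$ be a point of the periodic orbit following $W_1$.

\emph{Property a).} Follow the past of $x$, then a path from $\tau(x)$ to $J_0$, then $W_1$ forever. The resulting $G$-orbit has the same past edges and the same past values of $\tau$ as that of $x$. So it gives a point of $W^{uu}(x)$ in the stable manifold of the orbit of $p_G$. The intersection is transverse, so it persists for nearby points and diffeomorphisms.

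\emph{Property b).} Work in the box $Q_w$ whose $\tau$-interval contains $J$. Call a curve \emph{good} if it crosses $Q_w$ in the direction $y_s$, meets $\{\tau\in\ov{J_0}\}$, and satisfies $|dy_u|\le|dy_s|$ and $|d\tau|\le\varepsilon|dy_s|$. For small $\varepsilon$, domination makes this cone strictly invariant under the $G_e^{-1}$, and hence under the $F_e^{-1}$ when $h$ is close to $G$.

By the Markov and covering properties, the preimage of a good curve along $W_1$ or along $W_2$ contains a good curve. So every good curve contains a point whose backward orbit follows words $W_i$, with $\tau\in I$ at the start of each word. This backward orbit accumulates only on $\Lambda_h$.

Now take the path which has the future of $y$, preceded by a path from $J_0$ to $\tau(y)$, preceded by infinitely many words $W_i$ starting in $J_0$. It gives a point $z\in W^{ss}(y)$. Let $\sigma$ be a short arc of this leaf around $z$. The coordinate $\tau$ is constant on $\sigma$. A sufficiently high preimage of $\sigma$ along the past of $z$ contains a good curve, and the same is true for nearby arcs and nearby $h$. So each such arc contains a point $z'$ whose backward orbit under the $F_e$ accumulates only on $\Lambda_h$. The argument for (R) shows that this is its backward orbit under $h$, because $z'$ also follows the future of $z$ during one window. Thus $p_h\dashv z'$. Strong stable leaves vary continuously, so b) holds for all sets near $K'$. \qed

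\section{Proof of the technical lemma}

A generic system lies in the boundary of none of a given countable family of open or closed sets. We use this without further comment, for conditions involving rational intervals and continuations of cycles. In particular, a generic system has any such open property that can be obtained by arbitrarily small perturbations. Every statement below has a time-reversed version with the same proof.

\subsection{Local perturbations}
The \emph{orbit graph} has vertex set $\R$, and an edge from $x$ to $g_e(x)$ for each $x\in\hat D_e$. Reduced words in the letters and their inverses act by walking along this graph. A system is \emph{$L$-regular} if:
\begin{itemize}
\item no point is fixed by two non-commuting reduced words of length at most $L$;
\item no non-trivial reduced word of length at most $L$ has a fixed point with derivative $\pm1$.
\end{itemize}
It is \emph{regular} if this holds for every $L$.

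\begin{lem}\label{reg}
$L$-regularity is open and dense. For a regular system, each component of the orbit graph contains at most one simple closed walk. If $L$ is large compared with $N$, then for an $L$-regular system the $N$-neighborhood of every edge, with finitely many exceptions, is a tree.
\end{lem}

\begin{proof}
Openness follows from compactness. For density, take the $g_e$ polynomial of high degree on $\hat D_e$. A connected subgraph with $v$ vertices and $k$ edges imposes $k$ independent conditions on the coefficients, and has $v$ free positions. For almost all coefficients there is therefore no subgraph of bounded size with $k>v$. Likewise there is no simple closed walk of bounded length with derivative $\pm1$, since this is one more independent condition. Finally, the fixed points of each short word are isolated, hence finite in number.
\end{proof}

\begin{lem}\label{spread}
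Given $\varepsilon$, $B>1$ and bounds on $|g_e'|^{\pm1}$, there is $N$ with the following property. Let $(e,z)$ be an interior arrow. Suppose that, after deleting this edge, the $N$-neighborhood of one of its ends is a tree which does not contain the other end. Let $\varphi$ be a diffeomorphism supported in a sufficiently small interval $I\ni z$, with $B^{-1}\le\varphi'\le B$. Then the system obtained by replacing $g_e$ with $g_e\circ\varphi$ is conjugate to a system $\varepsilon$-close to $g$. The conjugacy is a $C^1$ diffeomorphism supported in small intervals around the vertices of the tree.
\end{lem}

\begin{proof}
By symmetry assume that the tree is around $z$. Put $\varphi_t=(1-t)\,id+t\varphi$. For the vertex $w(z)$ at distance $k\le N$ from $z$, define $h=w\circ\varphi_{1-k/N}\circ w^{-1}$ on $w(I)$. Put $h=id$ elsewhere.

Conjugation by $h$ turns $g_e\circ\varphi$ back into $g_e$ on $I$. Along an edge of the tree, it composes the old map with a conjugate of $\varphi_t\circ\varphi_{t'}^{-1}$, where $|t-t'|=1/N$. The finitely many words $w$ are almost affine on $I$. So derivatives change by a factor $1+O(B^2/N)+o(1)$ as $|I|\to0$. Nothing else changes.
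\end{proof}

Fix a letter $e$ and an open interval $I\subset D_e$, and let $I_0$ be the middle third of $I$. An \emph{excursion} is an interior path from a point $g_e(q)$, $q\in I$, to a point $p\in I$, which uses no arrow $(e,x)$ with $x\in I$. In a cyclic sequence of excursions, each end $p$ and the following $q$ form a \emph{visit} $(p,q)$.

\begin{lem}\label{short}
There is a universal constant $B$ with the following property. Consider a cyclic sequence of excursions carrying real weights. Suppose each visit satisfies $p=q$ or $p,q\in I_0$. Then some of these excursions form a new cyclic sequence whose mean weight is at least the original one, and there is a diffeomorphism $\varphi$ supported in $I$ such that $B^{-1}\le\varphi'\le B$ and $\varphi(p)=q$ at each new visit. One can also require $\varphi'(p)=2$ at all these visits, or $\varphi'(p)=1/2$ at all of them.
\end{lem}

\begin{proof}
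Identify $I$ with $(-1,1)$, and then with $\R$ by $\operatorname{artanh}$. Cut $\R$ into unit tiles, one of them centered at $0$. Each visit then lies in one tile. Replacing two visits $(p,q),(p',q')$ by $(p,q'),(p',q)$ splits the cyclic sequence in two. We always keep a part of largest mean weight. First do this until each tile has at most one visit.

Next suppose that two adjacent tiles are visited, and that both points $p,p'$, or both points $q,q'$, are within $1/10$ of their common endpoint. Split again. The new visit in the part we keep lies in the $1/10$-neighborhood of one of the two tiles. Assign it to that tile; the other tile is now unvisited. Thus visits always have distinct tiles, and protrude from them by at most $1/10$, only into unvisited tiles.

The process stops because the sequence gets shorter. At the end the points $p$ are $1/10$-separated, so are the points $q$, and the correspondence $p\mapsto q$ is increasing with displacement at most $6/5$. It extends to a compactly supported diffeomorphism with bounded displacement and derivative bounded above and below. Its derivatives at the points $p$ can be prescribed in any fixed compact subset of $(0,\infty)$. Bounded displacement implies that the derivative bounds survive the return to $I$.
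\end{proof}

\begin{rk}\label{join}
Let $\alpha$ be an interior path ending in $I_0$, and $\beta$ an interior path starting in $g_e(I_0)$. Cut them into excursions. Count the final piece of $\beta$ together with the initial piece of $\alpha$ as one formal excursion of weight $1$, and give weight $0$ to the others. The proof above gives $\varphi$ such that, after replacing $g_e$ by $g_e\circ\varphi$, there is an interior path from the start of $\alpha$ to the end of $\beta$.
\end{rk}

\begin{lem}[Connecting lemma]\label{conn}
Let $g$ be regular. Let $A$ be a compact interval or a contracting cycle, and let $A'$ be a compact interval or an expanding cycle, disjoint from $A$. Suppose there are paths $\alpha_n$ starting in $A$ and $\beta_n$ ending in $A'$ such that the end of $\alpha_n$ and the start of $\beta_n$ converge to the same point. Then there are systems arbitrarily close to $g$ with an interior path from $A$ to $A'$. In this conclusion, an interval can be replaced by its interior, and a cycle means its continuation.
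\end{lem}

\begin{proof}
Enlarge the $D_e$ slightly. For intervals it is enough to connect arbitrarily small neighborhoods, since we may then conjugate by a diffeomorphism $C^1$ close to the identity.

Along a subsequence, the concatenations $\alpha_n\beta_n$, centered at the jump, converge to a path $\xi$. If $\xi$ is finite we are done. Suppose $\xi$ has an arrow which lies on no simple closed walk. We can move the jump to this arrow, which is a bounded number of steps away. One side of this edge in the orbit graph is a tree, so Remark \ref{join} and Lemma \ref{spread} conclude.

Otherwise $\xi$ runs along a cycle $\Gamma$. Suppose $\Gamma$ is contracting; the expanding case is symmetric. Move the jump forward as long as $\beta_n$ follows the letters of $\Gamma$. Both sides of the jump still converge to $\Gamma$.

If $\beta_n$ ends in this way for infinitely many $n$, then $A'$ meets $\Gamma$. In that case $A'$ is an interval, and paths from $A$ come arbitrarily near it. If not, the next arrows of the $\beta_n$ accumulate on an arrow which starts on $\Gamma$ and does not belong to it. This arrow lies on no simple closed walk, and we conclude as before.
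\end{proof}

\subsection{Generic properties of systems}

\begin{lem}\label{stable}
Let $g$ be generic, let $A$ be a rational open interval or a contracting cycle, and let $S=\ov{F^+(A)}$.
\begin{itemize}
\item[a)] If $x\in\ov A$ and $x\dashv y$, then $y\in S$. Hence $S$ has arbitrarily small trapping neighborhoods.
\item[b)] If $A$ is an interval, every endpoint of a $D_e$ which lies in $S$ lies in $F^+(A)$.
\end{itemize}
\end{lem}

\begin{proof}
a) Let $T$ be a rational compact interval disjoint from $S$. Let $X(T)$ be the closure of the set of starting points of paths ending in $T$. By Lemma \ref{conn} and genericity, $X(T)\cap S=\emptyset$. In particular $S$ is invariant under all arrows.

Let $O$ be a neighborhood of $S$ whose closure contains no endpoint of a $D_e$ lying outside $S$. Inside a large interval, cover the complement of $O$ by finitely many such $T$, and let $X$ be the union of the $X(T)$. Finitely many components of $\R\setminus X$ meet $S$, and they are contained in $O$.

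If $V$ is one of these components, $V\cap D_e$ is empty or is an interval meeting $S$. Its image avoids $X$, because $X$ is backward invariant under interior arrows and any endpoint of $D_e$ in $V$ belongs to $S$. So the union of these components is forward invariant. The same is true of the interior $U$ of its closure.

Take a diffeomorphism $\phi$ close to the identity with $\phi(\ov U)\subset U$. The system $(\phi\circ g_e)$ has a trapping region containing $S$ and contained in $\ov O$. Let $T$ be a rational compact interval disjoint from $\ov O$. Then $g$ is a limit of systems for which no pseudo path with small jumps goes from $\ov A$ to $T$. Since $\dashv$ is closed, genericity gives the same property for $g$.

b) Suppose an endpoint $m$ of $D_e$ lies in $S$. Take an interior path from $A$ to a point $\varepsilon$-close to $m$. Among the points of this path which are $\varepsilon$-close to $m$, let $c$ be the farthest in the outward direction of $D_e$. Move the endpoint to just beyond $c$. The path remains interior, and the new endpoint lies in $F^+(A)$. This is an open condition, so it holds for $g$.
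\end{proof}

\begin{lem}\label{per}
Let $g$ be generic, and let $\mu$ be an ergodic measure whose arrows lie in the $D'_e$.
\begin{itemize}
\item[a)] If its exponent is positive (negative), its class contains an expanding (contracting) cycle.
\item[b)] If its exponent is zero, every open set $O\subset\R$ of positive measure meets both an expanding and a contracting cycle.
\end{itemize}
\end{lem}

\begin{proof}
a) Suppose the exponent is positive, and let $(x_n)$ be the points of a typical path. By Pliss' lemma there are $r>0$ and infinitely many $n>0$ such that the $r$-neighborhood of $x_n$ is pulled back along the path with uniform exponential contraction. Pass to a subsequence of these times along which $x_n$ converges. Two distant times $n'<n$ give an expanding cycle $\Gamma$ with $x_n\in W^u(\Gamma)$. Pulling back a point of $\Gamma$ from later and later such times shows that $x_n\in\ov{F^-(\Gamma)}$. So $\Gamma$ is in the class of $\mu$.

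b) No arrow has positive measure. Otherwise it would lie on a cycle, and by regularity $\mu$ would be carried by this cycle and have non-zero exponent. So the support contains an arrow $(e,z)$, $z\in O$, to which Lemma \ref{spread} applies. Let $I$ be a small interval centered at $z$.

Cut a typical path between two distant passages through the arrows $(e,x)$, $x\in I_0$, and close it by a jump. Give each excursion the weight $\log|\text{derivative}|$, including the arrow $e$ which precedes it. Visits have positive frequency, so the mean weight is close to $0$. Lemma \ref{short}, with $\varphi'=2$, creates an expanding cycle through $I$. With the opposite weights and $\varphi'=1/2$ it creates a contracting one. Lemma \ref{spread} and genericity conclude.
\end{proof}

\begin{lem}\label{blend}
For a generic system, a class $C$ containing a contracting cycle $\Gamma_0$ and an expanding cycle $\Gamma_1$ contains a blender.
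\end{lem}

\begin{proof}
The set $O=F^+(W^u(\Gamma_1))\cap F^-(W^s(\Gamma_0))$ is open and contained in $C$. By Lemma \ref{stable} it is non-empty, and some point $o\in O$ is reached from $\Gamma_0$. Go from $o$ to $W^s(\Gamma_0)$, turn many times around $\Gamma_0$, and return near $o$. This word has a contracting fixed point $p\in O$. Let $P$ be the word of its cycle. It suffices to create a blender near $p$ by an arbitrarily small perturbation.

Fix $q\in\Gamma_1$, with word $Q$. Since $p\in O$, there are a word $T$ and a point $u$ in the local unstable interval of $q$ with $T(u)=p$. This persists under perturbation. By Lemmas \ref{stable} and \ref{conn}, we can perturb so that there is a simple interior path $c$ from $p$ to $q$.

Some arrow of $c$ belongs to neither of the two cycles. A small bump at this arrow, with parameter $t$, makes $c_t(p)$ sweep a neighborhood of $q$. The points $Q_t^{-m}T_t^{-1}(p)$ tend to $q$ uniformly in $t$. So for large $m$ there is a small $t$ for which $L=T\circ Q^m\circ c$ fixes $p$. Moreover $|L'(p)|>1$.

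Replacing $P$ and $L$ by their squares, assume $0<P'(p)<1<L'(p)$. The words $P$ and $L$ do not commute, since otherwise they would have a common power. Change the derivative slightly at an arrow used by $L$ and not by $P$, so that $\log P'(p)/\log L'(p)$ is irrational.

There are then $a,b\ge1$ such that $P^aL^b$ and $L^bP^a$ have derivative in $(1/2,1)$ at $p$. These two words do not commute. For a nearby regular system their fixed points near $p$ are therefore distinct, and they bound a blender.
\end{proof}

\subsection{Measures on the boundary of a reachable set}

\begin{pro}\label{bdry}
Let $g$ be generic and let $J$ be a rational open interval. Every invariant measure on the paths contained in $\ov{F^+(J)}\setminus F^+(J)$ has negative exponent.
\end{pro}

\begin{proof}
We start from a regular system satisfying Lemma \ref{stable}, and show that an arbitrarily small perturbation has this property robustly. Given the allowed size of the perturbation, fix $N$ by Lemma \ref{spread}, with $B$ from Lemma \ref{short}. Then fix $L$ by Lemma \ref{reg}.

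\medskip
\noindent{\bf Step 1: making the maps affine.}
Put $S=\ov{F^+(J)}$ and let $\ell$ be small. Take a trapping neighborhood $U$ of $S$ inside its $\ell$-neighborhood, such that $\ov U$ contains no endpoint of a $D_e$ lying outside $S$. Choose a finite $\ell$-dense subset $\mathcal P$ of $S$, contained in $F^+(J)$ and containing the endpoints which lie in $S$. Enlarge $\mathcal P$ so that each of its points is reached from $J$ by an interior path inside $\mathcal P$.

On $\ov U\cap D_e$, replace $g_e$ by its affine interpolation between consecutive points of $\mathcal P\cup\partial U$. The region $U$ is still trapping, and $F^+(J)$ still contains $\mathcal P$. Smooth the corners in very small neighborhoods of these points. Finally, perturb slightly so that the slopes and constant terms of all the affine pieces are algebraically independent over $\mathbb Q$, and the points $g_e(\partial D_e)$ are rational.

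For small $\ell$ the new system, still called $g$, is $C^1$ close to the old one and $L$-regular. There are a compact set $U_0\subset U$, containing $\ov J$ and all $g_e(\ov U\cap D_e)$, and $r>0$ such that:
\begin{itemize}
\item[(A1)] if $x\in(U_0\cap D_e)\setminus F^+(J)$, then $[x-r,x+r]\subset U\cap\Int D_e$, and $g_e$ is affine on this interval.
\end{itemize}
For paths using only affine pieces we also have:
\begin{itemize}
\item[(A2)] No non-empty path has derivative $\pm1$. A point of a cycle is not reached from a rational number. Its only eventually periodic backward path is the one along the cycle.
\end{itemize}
To see (A2), write the pieces as $x\mapsto a_ix+b_i$. The endpoint of an eventually periodic backward path with pieces $i_1,i_2,\dots$ is a rational function of the coefficients. Its formal expansion is $b_{i_1}+a_{i_1}b_{i_2}+a_{i_1}a_{i_2}b_{i_3}+\cdots$. This series determines the sequence of pieces. It is not a polynomial, whereas a finite path from a rational number gives a polynomial.

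\medskip
\noindent{\bf Step 2: enlarging the reachable set.}
For an expanding cycle $\Gamma$, put $Z(\Gamma)=F^+(W^u(\Gamma))$. This set is generated by any small neighborhood of $\Gamma$. Let
\[
F=F^+(J)\cup Z(\Gamma_1)\cup\dots\cup Z(\Gamma_k),\qquad Y=\ov F\setminus F,
\]
where the $\Gamma_i$ are expanding cycles in $U$, possibly none. Then $F\subset U_0$, so (A1) applies on $Y$.

Call an expanding cycle $\Gamma\subset U$ \emph{large} if $W^u(\Gamma)$ contains an interval $(y-r,y+r)$ with $y\in Y$. An expanding cycle contained in $Y$ is large: take for $y$ a point of the cycle from which all backward derivatives have modulus at most $1$. We distinguish two kinds of large cycles.
\begin{itemize}
\item $\Gamma$ is \emph{free} if infinitely many arrows with both ends in $Y$ end in $Z(\Gamma)\cap\ov{F^-(\Gamma)}$.
\item $\Gamma$ is \emph{simple} if $\Gamma\subset Y$ and there is an infinite backward path $\beta$ in $Y$ with the following properties. Its last arrow ends on $\Gamma$ and does not belong to $\Gamma$. Its other arrows stay away from the last one. Its $\alpha$-limit set has only negative exponents.
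\end{itemize}

\noindent{\bf Claim 1.} {\it Suppose a forward path $(x_n)$ in $Y$ has unbounded derivatives $d_n$. Then there is a large $\Gamma$ such that all $x_n$ lie in $\ov{F^-(\Gamma)}$ and all but finitely many lie in $Z(\Gamma)$.}

Choose times $n_i$ with $|d_{n_i}|=\max_{n\le n_i}|d_n|\to\infty$ such that $x_{n_i}$ converges. By (A1), the interval $[x_{n_i}-r,x_{n_i}+r]$ is pulled back affinely along the path. For $j\gg i\gg1$, the inverse of the word between $n_i$ and $n_j$ contracts $[x_{n_j}-r,x_{n_j}+r]$ into its middle third. Its fixed point $q$ lies on an expanding cycle $\Gamma$, and $W^u(\Gamma)$ contains this interval. Pulling back $q$ from the times $n_l$, as $l\to\infty$, shows that each $x_n$ lies in $\ov{F^-(\Gamma)}$.

\medskip
\noindent{\bf Claim 2.} {\it Let $\nu$ be an ergodic measure in $Y$ with zero exponent, and suppose almost every forward path has bounded derivatives. Then $W^u(\Gamma)$ meets the support of $\nu$ for some expanding cycle $\Gamma\subset Y$.}

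Take a typical path starting at $x$. By (A1), all its initial words are interior and affine on a fixed interval $I$ centered at $x$. Apply Atkinson's recurrence theorem \cite{At} to the two-point extension which records the sign of the derivative. It gives initial words $w_i$, of increasing lengths, which converge to the identity.

For $j>i$, the map $w_jw_i^{-1}$ is a word, and it tends to $w_i^{-1}$ as $j\to\infty$. The open set $F$ is forward invariant. Consequently, in the middle half of $I$, it is invariant under both $w_i$ and $w_i^{-1}$ for large $i$.

Choose an interval $H\subset F$ close to $x$. By (A2) no $w_i$ has slope $1$. So among the words $w_i$ and $w_jw_i^{-1}$ there is an expanding one, $v$, which is so close to the identity that it moves the points of $I$ by less than $|H|$. Locally, $F$ is invariant under $v$ and $v^{-1}$.

The map $v$ has a fixed point $t$ in the closed convex hull of $H\cup\{x\}$. Otherwise the iterates of $H$ under $v$ or $v^{-1}$ would cover $x\notin F$. Since $v^{-n}(H)\to t$, we have $t\in\ov F$. The point $x$ lies in the unstable interval of $t$, so $t\notin F$. Hence the cycle of $t$ lies in $Y$, and it is the required cycle.

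\medskip
\noindent{\bf Claim 3.} {\it If $Y$ carries a measure with non-negative exponent, there is a free or a simple cycle.}

Suppose there is no free cycle. By Claim 1, a forward path in $Y$ with unbounded derivatives has only finitely many distinct arrows. By (A2) it is eventually periodic. Together with Claim 2, this shows that every ergodic measure in $Y$ with non-negative exponent has a point of its support in $W^u(\Gamma)$, for some expanding cycle $\Gamma\subset Y$.

There are only finitely many expanding cycles in $Y$. Otherwise infinitely many of their points $y$, chosen as above, would be less than $r$ apart. Fix one of these cycles, $\Gamma$. The other points $y$ would lie in $W^u(\Gamma)\cap\ov{F^-(\Gamma)}$, and $\Gamma$ would be free.

Let $\Gamma\subset Y$ be an expanding cycle. Take paths in $F$ whose ends converge to $\Gamma$, and follow them backward as long as they use the letters of $\Gamma$. They stay near $\Gamma$. In the limit we obtain an arrow from a point of $\ov F$ which ends on $\Gamma$ and does not belong to $\Gamma$.

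Every point of $Y$ is the end of an arrow starting in $Y$, except possibly the points of $\partial J$ and of the $g_e(\partial D_e)$, which are rational. By (A2), our arrow is therefore the last one of an infinite backward path $\beta_\Gamma$ in $Y$, whose points are all distinct. These points lie in $F^-(\Gamma)$. Since $\Gamma$ is not free, only finitely many of them lie in $Z(\Gamma)$. In particular the earlier arrows of $\beta_\Gamma$ stay away from the last one.

If $\Gamma$ is not simple, the $\alpha$-limit set of $\beta_\Gamma$ carries a measure with non-negative exponent. So there is an expanding cycle $\Gamma'\subset Y$ with $\beta_\Gamma\subset Z(\Gamma')$, and hence $Z(\Gamma)\subset Z(\Gamma')$. If no cycle were simple, iterating $\Gamma\mapsto\Gamma'$ in a finite set would give a cycle with $\beta_\Gamma\subset Z(\Gamma)$. We have just excluded this. Claim 3 is proved.

\medskip
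Start from $F_0=F^+(J)$. As long as $Y_{k-1}=\ov{F_{k-1}}\setminus F_{k-1}$ carries a measure with non-negative exponent, choose a free or simple cycle $\Gamma_k$ and put $F_k=F_{k-1}\cup Z(\Gamma_k)$. The points $y$ given by largeness are $r$-separated. So the process stops at some $F_m$, and $Y_m$ has only negative exponents.

\medskip
\noindent{\bf Step 3: making $F_m$ reachable from $J$.}
We choose an arrow $(e_k,z_k)$ for each $k$. If $\Gamma_k$ is simple, take the last arrow of its path $\beta$. For the remaining $k$, take one of the infinitely many arrows in the definition of a free cycle, not belonging to $\Gamma_k$. By Lemma \ref{reg} we can choose these so that their $N$-neighborhoods are disjoint trees, which avoid $\partial J$, the endpoints of the $D_e$, and the arrows chosen for simple cycles.

Both ends of $(e_k,z_k)$ lie in $Y_{k-1}$, and $g_{e_k}(z_k)\in Z(\Gamma_k)$. This arrow belongs to no $\Gamma_j$. For $j<k$ this is because $\Gamma_j\subset F_{k-1}$. For $j>k$ it is because $\Gamma_j$ is disjoint from $F_{j-1}$.

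Fix compact neighborhoods $N_k\subset Z(\Gamma_k)$ of the points $g_{e_k}(z_k)$. We will replace $g_{e_k}$ by $g_{e_k}\circ\varphi_k$, with $\varphi_k$ supported in a small interval $I_k\ni z_k$ such that $g_{e_k}(I_k)\subset N_k$.

Each $N_j$ is covered by finitely many images of a small neighborhood of $\Gamma_j$, and such a covering persists under $C^0$ small changes of the maps. So, if the $I_k$ are small enough, $N_j$ is reached from every neighborhood of $\Gamma_j$ in every system modified in this way. This gives the following fact.
\begin{itemize}
\item[($*$)] If a system is modified only on $I_1,\dots,I_k$, and in it $\Gamma_1,\dots,\Gamma_k$ are reached from $J$, then its set $F^+(J)$ equals $F_k$.
\end{itemize}
Indeed, modified arrows end in $N_1\cup\dots\cup N_k\subset F_k$, which gives one inclusion. For the other, consider a path of $g$ leading to a point of $F_k$, and keep only the part after its last modified arrow.

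We construct the $\varphi_k$ by induction. Suppose the first $k-1$ cycles are reached from $J$, so that ($*$) applies. The finitely many paths used to reach them lie in $F_{k-1}$, which does not contain $z_k$. We take the support of $\varphi_k$ disjoint from them.

\emph{$\Gamma_k$ is free.} There are paths from $J$ to points arbitrarily near $z_k$. There are also paths of $g$ from points arbitrarily near $g_{e_k}(z_k)$ to $\Gamma_k$. The latter use no modified arrow, since otherwise $\Gamma_k\subset F_{k-1}$. Remark \ref{join} gives $\varphi_k$.

\emph{$\Gamma_k$ is simple.} Along any $n$ consecutive arrows of $\beta$, the derivative is at most $C\lambda^n$ in modulus, for some $C$ and $\lambda<1$. Also $\beta$ stays away from the arrows already modified. Take an accumulation point of $\beta$, and a fixed path from $J$ to a point $c\in F_{k-1}$ very close to it.

From $c$, follow the letters of longer and longer final parts of $\beta$, omitting the last arrow. We obtain paths from $J$ whose ends converge to $z_k$, and whose arrows avoid a fixed neighborhood of $(e_k,z_k)$. A diffeomorphism $\varphi_k$, as $C^1$ close to the identity as we wish, sends one of these ends to $z_k$.

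Let $g^*$ be the final system. Its set $F^+(J)$ is $F_m$, and its arrows with both ends in $Y_m$ are unmodified. The conjugacies given by Lemma \ref{spread} for the free cycles have disjoint supports, and these avoid the arrows chosen for the simple cycles. So $g^*$ is conjugate to a system within the allowed distance of $g$, by a diffeomorphism which preserves $J$ and the $D_e$.

\medskip
\noindent{\bf Step 4: robustness.}
The set $S^*=\ov{F_m}$ is invariant under all arrows of $g^*$, since the endpoints of the $D_e$ in $S^*$ lie in $F_m$. There is $n$ such that every path of length $n$ in $Y_m$ has derivative of modulus less than $1/4$.

A path of length $n$ starting very near $S^*$ is close to a path in $S^*$. If the latter meets the open set $F_m$, so does the former, which then ends in $S^*$. Otherwise the distance to $S^*$ is at least halved. Thus $S^*$ has arbitrarily small trapping neighborhoods.

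For systems near $g^*$, the set $\ov{F^+(J)}$ therefore stays near $S^*$, while $F^+(J)$ contains any given compact subset of $F_m$. Hence $\ov{F^+(J)}\setminus F^+(J)$ lies in a small neighborhood of $Y_m$, and its exponents are negative. The same holds near the conjugate of $g^*$.
\end{proof}

\subsection{Proof of Lemma \ref{tech}}
Let $g$ be generic. Below, $\mathcal K$ denotes a compact chain transitive set of paths with arrows in the $D'_e$.

\medskip
\noindent{\bf Classes with interior.}
Suppose $\mathcal K$ is not hyperbolic and lies in a class $C$ which contains a rational open interval $J_0$. By Lemma \ref{stable}, $C\subset\ov{F^+(J)}\cap\ov{F^-(J)}$ for every rational open interval $J\subset C$. The set $\mathcal K$ carries an ergodic measure with non-negative exponent and one with non-positive exponent.

If one of them has zero exponent, Proposition \ref{bdry} and its time-reversed version show that it gives positive mass to $F^+(J_0)$ and to $F^-(J_0)$. By recurrence it gives positive mass to their intersection, which is an open subset of $C$. So in all cases Lemma \ref{per} shows that $C$ contains cycles of both kinds.

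By Lemma \ref{blend}, $C$ contains a blender. Apply Proposition \ref{bdry} and its time-reversed version to a rational interval inside this blender. They show that $\mathcal K$ is captured.

Being hyperbolic and being captured are open conditions on $\mathcal K$. By compactness, $C$ has a neighborhood in which every $\mathcal K$ is hyperbolic or captured.

\medskip
\noindent{\bf The other classes.}
Fix a small $\ell>0$. A class with empty interior has a neighborhood whose components are shorter than $\ell$. So we can cover the chain recurrent set by finitely many sets $U\setminus\ov{U'}$, with $U,U'$ trapping, each of which is a neighborhood of one of the two kinds just described. We may assume that the trapping regions $U_1,\dots,U_s$ involved have pairwise disjoint boundaries.

Their boundary points cut $\R$ into open intervals, which we call \emph{pieces}. An \emph{atom} is a maximal union of pieces lying in exactly the same regions $U_j$. For any system having these trapping regions, each class lies in one atom.

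Call an atom \emph{thin} if it meets the chain recurrent set of $g$ and is not contained in a neighborhood of the first kind. Its pieces are shorter than $\ell$. On each piece $P\subset D_e$ of a thin atom, replace $g_e$ by the affine map with the same values at the ends of $P$. The images of the pieces are unchanged, so the $U_j$ are still trapping. Then smooth the corners. This affects only very small neighborhoods of the $\partial U_j$, which contain no chain recurrent point. For small $\ell$ the new system is $C^1$ close to $g$.

Let $\mathcal K$ be a set of paths, as above, for the new system. If its atom is not thin, it is also a set of paths for $g$, so it is hyperbolic or captured for $g$. The blender and the paths which capture it lie in its class, hence in the same atom. They are unchanged, and we are done.

Suppose the atom is thin. A piece meeting $D'_e$ is contained in $D_e$. So each arrow of $\mathcal K$ is given by an affine map $g_e$ on a whole piece $P$, and $g_e(P)$ meets a piece $P'$ of the same atom. An end of a piece lies on the boundary of exactly one $U_j$. Call it \emph{inner} if the piece is contained in $U_j$, and \emph{outer} otherwise. The trapping property says:
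\begin{itemize}
\item an inner end of $P'$ does not belong to $g_e(\ov P)$;
\item an outer end of $P$ is not mapped into $\ov{P'}$.
\end{itemize}
Match the ends of $P$ and $P'$ using the orientation of $g_e$. An outer end of $P$ is mapped beyond the matching end of $P'$, which must then be outer. So the number of outer ends does not decrease along arrows. By chain transitivity it is constant on $\mathcal K$, and matching ends have the same type. There are three cases.
\begin{itemize}
\item If there is no outer end, then $g_e(\ov P)\subset P'$ for every arrow. After rescaling all pieces to length one, each arrow contracts, and $\mathcal K$ is hyperbolic.
\item If both ends are outer, then $g_e(P)\supset\ov{P'}$. Each arrow expands, and $\mathcal K$ is hyperbolic.
\item If exactly one end is outer, use on each piece the affine coordinate equal to $0$ at the outer end and $1$ at the inner end. Each arrow maps $0$ below $0$ and $1$ below $1$. It therefore decreases this coordinate by a definite amount, which is impossible along a bi-infinite path.
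\end{itemize}
So the new system has the required property. \qed

\end{document}
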